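\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\G}{\Gamma}
\newcommand{\U}{{\mathcal U}}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\begin{document}
\title{Connes' rigidity conjecture is generically true}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Connes conjectured that an ICC group with Kazhdan's property $\mathrm{(T)}$
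is determined by its von Neumann algebra. This is now known to be false in
general. We will show that it is true, in its strongest form, for a generic
limit of hyperbolic groups. We also show that every torsion-free non-cyclic
hyperbolic group has continuum many quasifinite simple Kazhdan quotients
which are $W^*$-superrigid. The factors of these groups have only the
obvious embeddings into their own amplifications.
\end{abstract}
\maketitle

\section{Results}
We recall that an infinite group $\G$ is ICC if its nontrivial conjugacy
classes are infinite, and is quasifinite if its proper subgroups are finite.
An ICC group $\G$ is $W^*$-superrigid if every group $\Lambda$ with
$L\Lambda\cong L\G$ is isomorphic to $\G$. Connes' rigidity conjecture
\cite{connes} asserts that every ICC group with Kazhdan's property
$\mathrm{(T)}$ is $W^*$-superrigid.

Following Gromov and Olshanskii \cite{olshanskii}, Ozawa \cite{ozawa}
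considered an uncountable family of quasifinite ICC quotients of a hyperbolic
Kazhdan group. He showed that a separable $\mathrm{II}_1$-factor contains only
countably many of them, so that the conjecture holds for this family up to
countable sets; see also \cite{popaicm}. Since then, Ioana, Popa and Vaes
\cite{ipv} have found the first $W^*$-superrigid groups, and Chifan, Ioana,
Osin and Sun \cite{cios} the first ones with property $\mathrm{(T)}$. The
latter are wreath-like products, and the proof rests on their infinite abelian
normal subgroups. In 2026 the conjecture was disproved by OpenAI and by Zhou
(see \cite{zhou}), while a proof for lattices with property $\mathrm{(T)}$
was given in \cite{openai}. These results do not apply to the groups of
\cite{ozawa}, which have no proper infinite subgroups at all.

A $k$-marked group is a quotient of the free group of rank $k$. The $k$-marked
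groups form a compact metrizable space, in which two groups are close if they
have the same relations up to a large length. Let $\cX_k$, $k\geq2$, be the
closure of the set of ICC hyperbolic groups in this space. The study of generic
limits of hyperbolic groups goes back to Champetier \cite{champetier}.
We write $M^t$ for the amplification of a $\mathrm{II}_1$-factor $M$ by $t>0$.

\begin{thm}\label{generic}
There is a dense $G_\delta$ subset of $\cX_k$ consisting of simple ICC groups
$\G$ with property $\mathrm{(T)}$ for which $M=L\G$ satisfies the following.
\begin{enumerate}
\item[(i)] Let $\Lambda$ be any group and $\alpha\colon L\Lambda\to M^t$ an
isomorphism. Then $t=1$, and there are a group isomorphism
$\varphi\colon\Lambda\to\G$ and $u\in\U(M)$ such that
$\alpha(\lambda)=u\varphi(\lambda)u^*$ for all $\lambda\in\Lambda$.
\item[(ii)] If $M\to M^t$ is a unital $*$-homomorphism, then $t\in\N$ and the
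homomorphism is unitarily conjugate to $x\mapsto1\otimes x\in\M_t(\C)\otimes M$.
\item[(iii)] $M$ is not the crossed product of a diffuse amenable von Neumann
algebra by a trace-preserving action of a group.
\end{enumerate}
\end{thm}

The next theorem says that the family in \cite{ozawa} can be chosen so that
Connes' conjecture holds for each of its members, with no exceptional set.

\begin{thm}\label{monster}
Every torsion-free non-cyclic hyperbolic group has continuum many pairwise
non-isomorphic quotients which are quasifinite, simple and ICC, have property
$\mathrm{(T)}$, and satisfy {\rm(i)--(iii)} of Theorem~\ref{generic}.
\end{thm}

To our knowledge, these are the first simple groups, and the first torsion
groups, known to be $W^*$-superrigid. Factors with an embedding rigidity like
(ii) were constructed by Popa and Vaes \cite{pv} and, with property
$\mathrm{(T)}$, in \cite{cios3}. In contrast, Suzuki \cite{suzuki} has recently
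shown that a factor with property $\mathrm{(T)}$ can have a nontrivial
fundamental group. The following is immediate, since the reduced $C^*$-algebra
of a non-amenable simple group has a unique trace \cite{bkko}.

\begin{cor}
Let $\G$ be as in Theorem~\ref{generic} or \ref{monster}. Then $L\G$ has
trivial fundamental group, and every unital endomorphism of $L\G$ is an inner
automorphism. If $C^*_{\mathrm{red}}\Lambda\cong C^*_{\mathrm{red}}\G$, then
$\Lambda\cong\G$.
\end{cor}

Let us describe the proof. As in \cite{ipv}, a second group $\Lambda$ with
$L\Lambda=L\G$ is encoded by its comultiplication $L\G\to L\G\vt L\G$.
If exotic comultiplications exist for a non-meager set of groups, then one
finite approximation serves for a set of groups which is dense in some open
set. By property $\mathrm{(T)}$, an embedding with this approximation then
exists for \emph{every} group in the open set. In particular it exists for a
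hyperbolic group $G$ and for its deep Dehn fillings. We use fillings in which
a free subgroup $E$ of $G$ becomes a direct product. There, relative solidity
shows where the image of $E$ lies. An estimate which is uniform in the filling
brings this information back to $G$, and finitely many subgroups $E$ suffice to
determine the embedding. Thus the rigidity of $\G$ comes from the groups near
$\G$. The method does not decide the conjecture for any given hyperbolic
group, and it does not give torsion-free examples.

The combination of property $\mathrm{(T)}$ with separability comes from
\cite{connes80,ozawa,popaicm}. Lemma~\ref{frame} is a standard consequence of
Popa's work \cite{popa}. Lemma~\ref{solid} is a variant of Ozawa's solidity
theorem \cite{solid,bo} with coefficients (cf.\ \cite{isono}), and
Lemma~\ref{limit} follows Christensen's perturbation argument
\cite{christensen}. Dehn fillings were used for von Neumann algebras, in a
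different way, in \cite{cik,cios}. Dahmani and Guirardel \cite{dg} recover a
group from its Dehn fillings, which is similar in spirit.

\section{Proofs}
Let $\G$ be an ICC group, $A$ a finite factor, and $\cM=L\G\vt A$ with its
normalized trace $\tau$. For $H\le\G$ we put $\cM_H=LH\vt A$, with conditional
expectation $\E_H$. For $Z\subset\G$, let $e_Z$ be the projection of
$L^2\cM=\ell^2\G\otimes L^2A$ onto $\ell^2Z\otimes L^2A$. An element $x$ is
\emph{supported} in $Z$ if $e_Zx=x$. Its Fourier coefficients are the elements
$\E_A(\gamma^{-1}x)$ of $A$. A sequence $(\xi_n)$ \emph{escapes} from $H$ if
$\|e_{FHF}\xi_n\|_2\to0$ for every finite $F\subset\G$. We write $\Tr$ for the
trace on $\B(\ell^2\G)\vt A$ with $\Tr(e_{\{1\}})=1$.

A \emph{representation} is a homomorphism $\Theta\colon\G\to\U(p\cM p)$, where
$p=\Theta(1)$ is a nonzero projection. Commutants are taken in $p\cM p$.
We call $\Theta$ \emph{coarse} if the left action of $\G$ and the right action
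of $A$ on $pL^2\cM$ extend to a normal representation of $L\G\vt A^{\op}$.
This passes to $\Theta(\cdot)r$ for $r\in\Theta(\G)'$. For a normal functional
$\phi$ on $L\G\vt A^{\op}$, the norm of $\phi(g\otimes\cdot)$ tends to $0$ as
$g\to\infty$. Hence a coarse $\Theta$ satisfies
\begin{equation}\label{mix}
\lim_{g\to\infty}\|\E_A(a\Theta(g)b)\|_2=0\qquad(a,b\in\cM).
\end{equation}
A \emph{diagonal part} of $\Theta$ is a nonzero partial isometry $v\in p\cM$
with $q=v^*v\in A$ and $\Theta(g)v=v(g\otimes\pi(g))$ for some homomorphism
$\pi\colon\G\to\U(qAq)$.

We will use the inequality of Haagerup and Pisier \cite{hp}: if
$g_1,\ldots,g_J\in\G\subset L\G$ freely generate a free group and $X_j$ are any
contractions, then
\begin{equation}\label{khin}
\Big\|\sum_{j=1}^Jg_j\otimes X_j\Big\|_{\min}\le2\sqrt J .
\end{equation}
We also use Popa's intertwining theorem \cite{popa} (see \cite[Appendix F]{bo}).
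For $K,H\le\G$ and a nonzero projection $r\in\Theta(K)'$, exactly one of the
following holds. Either $\Theta(g_n)r$ escapes from $H$ for some $g_n\in K$, or
there are a homomorphism $y$ from $K$ into the unitary group of a corner of
some $\M_l(\cM_H)$ and a nonzero partial isometry $v\in\M_{1,l}(r\cM)$ with
$\Theta(g)v=vy(g)$ for $g\in K$.

Let us call a partial isometry $v\in p\cM$ a \emph{$(K,H)$-frame} if
$vv^*\in\Theta(K)'$ and $v^*\Theta(K)v\subset\cM_H$. It is \emph{full} if
$vv^*=p$.

\begin{lem}\label{frame}
Let $\Theta$ be coarse, $K\le\G$ infinite, and $H\le\G$ ICC and malnormal.
\begin{enumerate}
\item[(a)] If $v_1,v_2$ are $(K,H)$-frames, then $v_1^*v_2\in\cM_H$.
\item[(b)] There are a $(K,H)$-frame $v$ and $g_n\in K$ such that
$\Theta(g_n)(p-vv^*)$ escapes from $H$. The range of $v$ contains the range of
every $(K,H)$-frame.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y_1,y_2$ be homomorphisms from $K$ into unitary groups of corners of
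$\M_l(\cM_H)$, and assume that the Fourier coefficients of $y_1(g)$ tend to $0$
as $g\to\infty$. We claim that every $x=xy_2(1)\in\M_l(\cM)$ with
$y_1(g)x=xy_2(g)$ lies in $\M_l(\cM_H)$. Indeed, $z=x-\E_H(x)$ satisfies the
same equations, so $\|z\|_2^2\le\|\E_H(z^*y_1(g)z)\|_2$. For
$\gamma,\gamma'\notin H$, malnormality implies that
$\E_H(\gamma y_1(g)\gamma')$ involves at most one coefficient of $y_1(g)$.
Hence the right-hand side tends to $0$, and the claim follows. Together with
\eqref{mix}, it gives (a).

Let $v,y$ be as in Popa's theorem. We may assume that $y(1)$ is the support of
$\E_H(v^*v)$. Since $y(g)\E_H(v^*v)=\E_H(v^*\Theta(g)v)$, the coefficients of
$y(g)$ tend to $0$. So $v^*v\in\M_l(\cM_H)$ by the claim. Since $\cM_H$ is a
factor, we may take $l=1$, and then $v$ is a frame. Now take a maximal family of
frames with orthogonal ranges. By factoriality again, we may make their initial
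projections orthogonal. Their sum $v$ satisfies the first assertion of (b).
If $v'$ is any frame, then $(p-vv^*)v'$ intertwines $\Theta(K)(p-vv^*)$ into
$\cM_H$, and so it vanishes.
\end{proof}

\begin{lem}\label{solid}
Let $\G$ be finitely generated and hyperbolic relative to a malnormal exact ICC
subgroup $P=P_1\times P_2$, where $P_1$ contains a non-abelian free group and
$P_2$ is infinite. Then every coarse $\Theta$ has a full $(P,P)$-frame.
\end{lem}
\begin{proof}
Let $v$ be the $(P_2,P)$-frame of Lemma~\ref{frame}(b). For $g\in P_1$,
$\Theta(g)v$ is also a $(P_2,P)$-frame. Hence $vv^*$ commutes with $\Theta(P_1)$
and $v^*\Theta(P_1)v\subset\cM_P$. Thus $v$ is a $(P,P)$-frame. Suppose that
$r=p-vv^*\neq0$, and let $u_n\in\Theta(P_2)r$ escape from $P$.

Let $\mathcal B\subset\B(\ell^2\G)$ be the $C^*$-algebra generated by the right
translations and by those $f\in\ell^\infty\G$ for which, for each $s\in\G$,
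$f(s\gamma)-f(\gamma)\to0$ as $\gamma$ leaves all the sets $FPF$ with $F$ finite.
By Oyakawa's theorem \cite{oyakawa}, $\G$ is bi-exact relative to $P$. This
means that $\G$ acts amenably on the spectrum of this algebra of functions
\cite[\S15.2]{bo}. So $\mathcal B$ is nuclear. Let $\mathcal D$ be the
$C^*$-algebra generated by the left action of $\cM$ and the right action of $A$
on $L^2\cM$. For a free ultrafilter $\omega$, define a functional on the
algebraic tensor product $\mathcal D\odot\mathcal B$ by
$$\phi(X\otimes T)=\lim_\omega\langle X(T\otimes1)u_n,u_n\rangle .$$
We check that $\phi$ is positive. It suffices to consider $\phi(Y^*Y)$ for
$Y=\sum_ia_ib_i^{\op}\otimes T_i$, with $a_i\in\cM$ and $b_i\in A$. Since
$$|\phi(ab^{\op}\otimes T)|
=\big|\lim_\omega\langle b^{\op}(T\otimes1)u_n,a^*u_n\rangle\big|
\le\|a\|_2\|b\|\|T\|,$$
Kaplansky's density theorem lets us assume that the $a_i$ are finitely supported.
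Such elements and $\mathcal B\otimes1$ preserve the bounded escaping sequences,
and commute asymptotically on them. Hence
$\phi(Y^*Y)=\lim_\omega\|\sum_ia_ib_i^{\op}(T_i\otimes1)u_n\|_2^2\geq0$.
By nuclearity, $\phi$ has norm $\tau(r)$ for the minimal tensor norm.

Take free elements $g_1,\ldots,g_5\in P_1$, put $y_j=\Theta(g_j)r$, and choose
finitely supported contractions $x_j\in\cM$ with $\|x_j-y_j\|_2<\e$. We regard
right multiplication by $x_j^*$ as a contraction
$X_j\in A^{\op}\otimes_{\min}\mathcal B$. By coarseness and \eqref{khin},
$Y=\sum_j(y_j\otimes1)X_j$ has minimal norm at most $2\sqrt5$. On the other hand,
$y_j$ commutes with $u_n$, so that $\phi(Y)=\sum_j\tau(y_jx_j^*)$. It follows
that $5\tau(r)-5\e\le2\sqrt5\,\tau(r)$, which is absurd for small $\e$.
\end{proof}

The next estimate will keep the frames of Lemma~\ref{solid} from running off to
infinity when the group varies.

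\begin{lem}\label{local}
Let $\Theta$ be coarse, $P\le\G$, $v$ a $(P,P)$-frame, and $y(g)=v^*\Theta(g)v$.
Let $\sigma\colon\G/P\to\G$ be a section, $B,C\subset\G$ finite sets, and $Z$ a
union of cosets $\gamma P$. Assume that
$$\sigma(s\gamma P)^{-1}s\,\sigma(\gamma P)\in C
\qquad\text{whenever }s\in B\text{ and }s\gamma P\subset Z.$$
Let $g_1,\ldots,g_J\in P$ be free, let $x_j\in\cM$ be contractions supported in
$B$, and let $\xi=\xi y(1)\in\cM$ be a contraction with
$\|x_j\xi-\xi y(g_j)\|_2\le\e$ for all $j$. Then
$$\|e_Z\xi\|_2^2\le\e+2|C|/\sqrt J .$$
\end{lem}
\begin{proof}
We use $\sigma$ to identify $L^2\cM$ with
$\ell^2(\G/P)\otimes\ell^2P\otimes L^2A$. By assumption, the operator $e_Zx_j$
has the form $\sum_{c\in C\cap P}\lambda_P(c)X_{j,c}$. Here $\lambda_P$ is the
left regular representation on $\ell^2P$, and
$X_{j,c}\in\B(\ell^2(\G/P))\odot A$ acts on the other two factors, with $A$ on
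the left. Being Fourier coefficients of a contraction, the $X_{j,c}$ are
contractions. Let $R_j$ be right multiplication by $y(g_j)^*$. It commutes with
$e_Z$, $\lambda_P(c)$ and $X_{j,c}$.

Left multiplication by $v$ embeds $y(1)L^2\cM_P$ into $pL^2\cM$ as a $P$-$A$
bimodule. By coarseness, after taking adjoints, the right action of $P$ through
$y$ and the left action of $A$ on $L^2\cM_P$ are continuous for the minimal
tensor product of $LP^{\op}$ and $A$. So \eqref{khin} gives
$\|\sum_jR_jX_{j,c}\|\le2\sqrt J$. Therefore
$$J\|e_Z\xi\|_2^2=\sum_j\langle e_Z(\xi y(g_j)),\xi y(g_j)\rangle
\le J\e+\Big|\sum_j\langle R_je_Zx_j\xi,\xi\rangle\Big|
\le J\e+2|C|\sqrt J .\qedhere$$
\end{proof}

\begin{lem}\label{glue}
Let $G$ be an ICC hyperbolic group with a finite symmetric generating set
$S\ni1$. There is a family $\cE$ of at most $6+8|S|$ non-abelian free malnormal
quasiconvex subgroups of $G$ with the following property. If a coarse
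representation $\Theta$ of $G$ has a full $(E,E)$-frame for every $E\in\cE$,
then it has a diagonal part $v$ with $vv^*=p$.
\end{lem}
\begin{proof}
Let $\mu$ be the uniform measure on $S$. By the theorem of Maher and Sisto
\cite{ms}, six independent elements with law $\mu^{*n}$ freely generate a
hyperbolically embedded, hence malnormal and quasiconvex, subgroup of $G$ with
probability tending to $1$. If $w$ has law $\mu^{*(n-1)}$ and $s\in S$, then the
law of $sw$ is at most $|S|\mu^{*n}$. So there are $w_1,\ldots,w_4,a,w\in G$ such
that, for every $s\in S$, the tuple $(w_1,\ldots,w_4,a,sw)$ is a basis of a
malnormal quasiconvex free subgroup. Put
$$H_1=\langle w_1,w_2\rangle,\quad H_2=\langle w_3,w_4\rangle,\quad
H_3=\langle a,w\rangle,\quad H_{ij}=\langle H_i,H_j\rangle\ \ (i\neq j).$$
Let $\cE$ consist of these six groups and of the groups $\langle H_i,g\rangle$,
where $i\in\{1,2\}$, $g\in\{a,b,ab,ab^{-1}\}$, $b=sw$ and $s\in S$. They are free
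factors of the subgroups above, and so are malnormal and quasiconvex.

Let $v_i$ be a full $(H_i,H_i)$-frame. If $H_i\le E\in\cE$ and $v_E$ is a full
$(E,E)$-frame, then $v_E^*v_i\in\cM_E$ by Lemma~\ref{frame}(a). Hence $v_i$ is
also an $(E,E)$-frame, and $v_ie_Ev_i^*=v_Ee_Ev_E^*$. In particular,
$u_{ij}=v_i^*v_j\in\cM_{H_{ij}}$. Consider the projections
$$Q_i=v_ie_{H_i}v_i^*,\qquad Q_{ij}=v_ie_{H_{ij}}v_i^*=v_je_{H_{ij}}v_j^*$$
in $\B(\ell^2G)\vt A$, and let $\{i,j,l\}=\{1,2,3\}$. We have $Q_i\le Q_{ij}$ and
$Q_{il}Q_{jl}=Q_l$, so that $Q_iQ_j=Q_iQ_lQ_j$. Also, $u_{ij}=u_{il}u_{lj}$ is
supported in $H_{ij}\cap H_{il}H_{lj}=H_iH_j$. Thus
$$\|Q_iQ_j\|_{2,\Tr}^2=\|e_{H_iH_j}u_{ij}\|_2^2=\tau(p).$$
So $Q_iQ_lQ_j$ and $Q_lQ_j$ have the same norm, whence $Q_iQ_j=Q_lQ_j$. Taking
adjoints, we also have $Q_jQ_i=Q_jQ_l$. It follows that
$Q_1Q_2=Q_1Q_3=Q_2Q_3=Q_2Q_1$ is a projection of trace $\tau(p)$.

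Its range is a right $A$-module isomorphic to $qL^2A$, where $q\in A$ is a
projection with $\tau(q)=\tau(p)$. Let $v$ be the vector corresponding to $q$.
Since $v\in v_iL^2\cM_{H_i}$ for $i=1,2$, we have
$v^*v\in L^1\cM_{H_1}\cap L^1\cM_{H_2}=L^1A$. Hence $v^*v=q$ and $vv^*=p$, and
$v$ is an $(E,E)$-frame whenever $E\in\cE$ contains $H_1$ or $H_2$. We replace
$\Theta$ by $v^*\Theta(\cdot)v$. Then $\Theta(g)$ is supported in
$\langle H_1,g\rangle\cap\langle H_2,g\rangle=\langle g\rangle$ for
$g\in\{a,b,ab,ab^{-1}\}$.

Write $\Theta(a)=\sum_ma^m\otimes\alpha_m$ and
$\Theta(b)=\sum_nb^n\otimes\beta_n$. From the supports of $\Theta(ab)$ and
$\Theta(ab^{-1})$ we get $\alpha_m\beta_n=\alpha_m\beta_n^*=0$ unless
$m=n\in\{0,1\}$. Since $\sum_m\alpha_m^*\alpha_m=q$, only $\beta_0$ and $\beta_1$
can be nonzero, and
$$\beta_1\beta_0=\sum_m(\alpha_m\beta_1^*)^*(\alpha_m\beta_0)=0.$$
So $\Theta(b^n)\beta_0=\beta_0^{n+1}$ lies in $A$ and has $2$-norm $\|\beta_0\|_2$
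for all $n\geq 1$. By \eqref{mix}, $\beta_0=0$. Thus $\Theta(sw)\in sw\otimes A$
for all $s\in S$. Since $1\in S$, we conclude that $\Theta(g)\in g\otimes A$ for
all $g\in G$.
\end{proof}

We turn to Dehn fillings. A family of subgroups $\{A_i\}$ is \emph{malnormal} if
$A_i\cap\gamma A_j\gamma^{-1}\neq1$ implies $i=j$ and $\gamma\in A_i$. Let us call
an ICC hyperbolic group \emph{tame} if it is equipped with a finite, possibly
empty, malnormal family of finite subgroups of odd order whose conjugates contain
all nontrivial elements of finite order. A quotient of a tame group is
\emph{admissible} if it is tame, with a family that includes isomorphic images of
the old members. The tame groups are needed only for Theorem~\ref{monster}.

For $N\lhd E\le G$, let $G(N)$ be the quotient of $G$ by the normal closure of
$N$. We say that $N$ is \emph{deep} if it has no nontrivial element in a large
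ball of $G$. The ball of radius $r$ in $G$, and its image in a quotient, are
denoted by $B_r$.

\begin{lem}\label{fill}
Let $G$ be an ICC hyperbolic group and $E$ a proper malnormal quasiconvex free
subgroup. For all sufficiently deep $N\lhd E$, the group $P=E/N$ embeds in
$W=G(N)$, and the following hold.
\begin{enumerate}
\item[(a)] $W$ is hyperbolic relative to $P$, and $P$ is malnormal. As the depth
of $N$ tends to infinity, $W$ tends to $G$, and each $\gamma\in G\setminus E$ is
eventually mapped outside $P$.
\item[(b)] There is a section $\sigma\colon W/P\to W$ such that
$\sigma(s\gamma P)^{-1}s\,\sigma(\gamma P)\in B_D$ whenever $s\in B_r$ and
$s\gamma P\cap B_{R(r)}=\emptyset$. Here $D$ and $R(r)$ do not depend on $N$.
\item[(c)] If $P$ is finite, then $W$ is ICC and hyperbolic. If moreover $G$ is
tame and $|P|$ is odd, then $W$ is an admissible quotient.
\end{enumerate}
\end{lem}
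\begin{proof}
The peripheral family will be $\{E\}$, together with the finite groups $A_i$ if
$G$ is tame. It is malnormal, and $G$ is hyperbolic relative to it
\cite{bowditch}. By the Dehn filling theorem \cite{osin,gm}, $P$ and the $A_i$
embed in $W$, the group $W$ is hyperbolic relative to them, and $G\to W$ is
injective on any given ball once $N$ is deep enough. Let $X$ be the cusped space
of $W$, obtained from its Cayley graph by attaching a combinatorial horoball to
each peripheral coset \cite{gm}. It is $\delta$-hyperbolic for a $\delta\geq1$
which is independent of $N$ \cite[Proposition 2.3]{agm}; see also the appendix
to \cite{agol}. (Horoballs over the fixed finite groups $A_i$ are uniformly
quasi-isometric to rays, and do not affect this.) Let $L$ be a large multiple of
$\delta$. The part of a horoball of depth at least $L$, which we call an
$L$-horoball, is convex \cite[Lemma 3.26]{gm}.

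Below, ``bounded'' means bounded independently of $N$. Elements of $W$ at bounded
distance in $X$ are at bounded word distance. By convexity, an element of $P$ of
bounded word length is the image of an element of $E$ of bounded length. Every
relation of bounded length in $W$ holds in $G$ if $N$ is deep. The last two facts
prove the final assertion of (a).

For (b), let $\sigma(\gamma P)$ be the element lying above a point nearest to $1$
in the $L$-horoball $\mathcal H$ of $\gamma P$. Then $s^{-1}\sigma(s\gamma P)$
lies above a point of $\mathcal H$ nearest to $s^{-1}$. If $s\in B_r$ and
$s\gamma P$ misses a sufficiently large ball $B_{R(r)}$, then a geodesic from $1$
to $s^{-1}$ stays far from $\mathcal H$. So the two nearest points are within a
fixed multiple of $\delta$ of each other. This proves (b).

We next show that the peripheral family of $W$ is malnormal. Suppose that
$h\neq1$ preserves two distinct $L$-horoballs. Choose such a pair
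$\mathcal H_1,\mathcal H_2$ at minimal distance, and a shortest geodesic between
them. Since their distance is at least $2L$, the element $h$ moves each point of
the geodesic by less than $L$. If the geodesic met a third $L$-horoball, then $h$
would preserve that one too, contrary to minimality. So the geodesic has depth at
most $L$. Let $\gamma_i\in W$ lie above its $i$-th vertex. After conjugating, we
may assume that $\gamma_0=1$. All the elements $\gamma_i^{-1}h\gamma_i$ have
bounded length. If the geodesic is long, two of them coincide, for bounded $i,j$
with $j\geq i+3L$. Then $c=\gamma_j\gamma_i^{-1}$ has bounded length and commutes
with $h$. Lifting this relation to $G$ and using malnormality there, we see that
$c$ preserves $\mathcal H_1$. So $\gamma_i$ and $\gamma_j$ are equally far from
$\mathcal H_1$, which is absurd. If the geodesic has bounded length, then the
whole configuration lifts to $G$, again contradicting malnormality. This
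completes the proof of (a).

Every finite subgroup of $W$ has an orbit of bounded diameter in $X$. If this
orbit lies deep in a horoball, the subgroup is conjugate into a peripheral
subgroup. Otherwise, a conjugate of it lies in a bounded ball and lifts to a
finite subgroup of $G$. If the subgroup is normal, it is trivial: by malnormality
in the first case, and because its lift is normal in the second. Now let $P$ be
finite. Then $W$ is hyperbolic, has no nontrivial finite normal subgroup, and is
not metabelian since it is close to $G$. So it is ICC. The description of the
finite subgroups gives the rest of (c).
\end{proof}

We now fix an ICC hyperbolic marked group $\G_0$ with property $\mathrm{(T)}$.
Let $S$ consist of $1$, the marked generators and their inverses. There is
$\kappa>0$ such that any vector $\xi$ in a unitary representation of $\G_0$ is
within $\kappa^{-1}\max_{s\in S}\|s\xi-\xi\|$ of an invariant vector. The
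quotients of $\G_0$ form a clopen set of marked groups. The ICC property is a
closed condition, since a finite conjugacy class is visible in a finite ball.

Given $d\in\{0,1\}$, $m\geq1$ and an ICC quotient $\G$ of $\G_0$, we take
$$A=\M_m(L(\G^d)),\qquad \cM=\cM(\G)=\M_m(L(\G\times\G^d)).$$
A \emph{polynomial} is an element of $\M_m(\C[\G_0\times\G_0^d])$. It is
\emph{contractive} if its norm in the full $C^*$-algebra is at most $1$.
Every contraction in $\cM(\G)$ is a $2$-norm limit of contractive polynomials.
If $\G_n\to\G$, the polynomials define a trace-preserving embedding of $\cM(\G)$
into the ultraproduct $\prod_\omega\cM(\G_n)$.

A representation $\Theta$ is \emph{orthogonal} if
$\tau(\Theta(g)(1\otimes h))=0$ for all $g\in\G\setminus\{1\}$ and $h\in\G^d$.
An orthogonal representation is coarse. Indeed, let $\G\times\G^d$ act on
$pL^2\cM$ on the left and right. The vector $p$ generates a subrepresentation of
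the regular representation. Right multiplication by $\M_m(L\G\otimes1)$ commutes
with this action, and the translates of the subrepresentation span $pL^2\cM$.

A \emph{datum} consists of $d$, $m$, a rational $c\in(0,1/2]$, and polynomials
$x_s$ $(s\in S)$ with coefficients in $\mathbb Q(i)$. We write $O(\delta)$ for a
quantity bounded by $\delta$ times a constant which depends only on $\kappa$ and
$|S|$. Let $\delta>0$ be sufficiently small in terms of $c$, $\kappa$ and $|S|$.
With the datum we associate the set $\cW$ of ICC quotients of $\G_0$ which have an
orthogonal representation $\Theta$ \emph{without} a diagonal part, such that
$$c\le\tau(p)\le1/2\qquad\text{and}\qquad\|\Theta(s)-x_s\|_2\le\delta\quad(s\in S).$$
There are countably many data. If $\G$ lies in none of the sets $\cW$, then,
after doubling $m$ if necessary, we see that
\begin{equation}\label{D}
\text{every orthogonal representation of $\G$ has a diagonal part.}
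\end{equation}

\begin{lem}\label{limit}
Every $\G\in\overline{\cW}$ has a coarse representation $\theta$ in $\cM(\G)$
with $\|\theta(s)-x_s\|_2=O(\delta)$ for all $s\in S$.
\end{lem}
\begin{proof}
Let $\G_n\in\cW$ tend to $\G$, with representations $\Theta_n$. They define a
representation $\Theta$ of $\G$ in $\cN=\prod_\omega\cM(\G_n)\supset\cM=\cM(\G)$,
which satisfies the orthogonality relations. Put $p=\Theta(1)$, and let
$\mathcal K$ be the closed span of $\Theta(\G)\cM$ in $L^2\cN$. As above, the
actions on $\mathcal K$ extend normally to $L\G\vt A^{\op}$.

Let $e$ be the Jones projection of the basic construction
$\langle\cN,e\rangle$. This is a semifinite factor, and we use the $2$-norm of its
canonical trace. Since $x_s\in\cM$, we have $\|[\Theta(s),e]\|_2\le2\delta$ for
$s\in S$. There is a projection $p_0\in\cM$ with $\|p-p_0\|_2=O(\delta)$. The
element $pep$ is $O(\delta)$-close to $p_0e$ and is $O(\delta)$-invariant under
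conjugation by $\Theta(S)$. By property $\mathrm{(T)}$, the closed convex hull of
its orbit contains an invariant element $e'$ with $\|e'-p_0e\|_2=O(\delta)$. The
spectral projection $f=\chi_{[1/2,1]}(e')$ commutes with $\Theta(\G)$, has its
range in $\mathcal K$, and is $O(\delta)$-close to $p_0e$.

The polar part $V_0$ of $fp_0e$ is $O(\delta)$-close to $p_0e$, and
$f-V_0V_0^*$ has trace $O(\delta)$. Since $\tau(p)\le1/2$, this remainder is
equivalent to a subprojection of $(1-p_0)e$. We obtain a partial isometry $V$
with $VV^*=f$, $V^*V\le e$ and $\|V-p_0e\|_2=O(\delta)$. Define
$\theta(g)\in\cM$ by $\theta(g)e=V^*\Theta(g)V$. Then $\theta(s)$ is
$O(\delta)$-close to $x_s$. Since $V$ embeds the bimodule $\theta(1)L^2\cM$ into
$\mathcal K$, the representation $\theta$ is coarse.
\end{proof}

The following proposition is the main step.

\begin{prop}\label{key}
Let $G\in\overline{\cW}$ be hyperbolic. Then there are a malnormal quasiconvex
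free subgroup $E\le G$ and arbitrarily deep normal subgroups $N\lhd E$ of finite
odd index such that $G(N)\notin\overline{\cW}$.
\end{prop}
\begin{proof}
Suppose not. Let $\theta$ be given for $G$ by Lemma~\ref{limit}, put
$q=\theta(1)$ and $\cM=\cM(G)$, and let $\cE$ be as in Lemma~\ref{glue}. We fix
$E\in\cE$, with basis $a_1,\ldots,a_l$.

For odd $n\geq3$, let $F_n$ be the free product of $l$ copies of $\Z/n\Z$. The
natural map $E\to P_n=F_n\times F_{n+2}$ is onto, because $n$ and $n+2$ are
coprime. Its kernel $N_n$ becomes arbitrarily deep as $n\to\infty$. Put
$W_n=G(N_n)$. The group $P_n$ is ICC and exact. It has a free subgroup of odd
index in each factor, so it is residually a finite group of odd order. By the
Dehn filling theorem for $(W_n,P_n)$, the group $W_n$ is a limit of groups $G(N)$
with $N\supset N_n$ deep and of odd index. So our assumption gives
$W_n\in\overline{\cW}$ for large $n$. Let $\theta_n$ be given for $W_n$ by
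Lemma~\ref{limit}. By Lemmas~\ref{fill}(a) and \ref{solid}, it has a full
$(P_n,P_n)$-frame $v_n$. We put $y_n(g)=v_n^*\theta_n(g)v_n$ for $g\in E$.

Since $W_n\to G$, we have $\cM\subset\cN=\prod_\omega\cM(W_n)$. The $\theta_n$
define a representation $\Theta$ of $G$ in $\cN$ with
$\|\Theta(s)-\theta(s)\|_2=O(\delta)$ for $s\in S$. Property $\mathrm{(T)}$ gives
a contraction $w=(w_n)\in\Theta(1)\cN q$ such that $\Theta(g)w=w\theta(g)$ for all
$g\in G$ and $\|w-q\|_2=O(\delta)$. The element $b=\E_{\cM}(w^*w)$ commutes with
$\theta(G)$, and its support $q_E\le q$ satisfies $\tau(q-q_E)=O(\delta)$. Put
$\xi_n=w_n^*v_n$, $\xi=(\xi_n)$ and $y(g)=(y_n(g))$. Then
\begin{equation}\label{int}
\theta(g)\xi=\xi y(g),\qquad \xi y(g)\xi^*=\theta(g)w^*w\qquad(g\in E).
\end{equation}

We claim that for every $\e>0$ there is $R$ such that
\begin{equation}\label{tight}
\lim_\omega\|\xi_n-e_{B_RP_n}\xi_n\|_2\le\e .
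\end{equation}
Let $D$ be as in Lemma~\ref{fill}(b), and choose $J$ with
$4|B_D|\le\e^2\sqrt J$. The commutators $g_j=[a_1^j,a_2]$, $1\le j\le J$, are free
in $P_n$ for $n>J$. Choose contractive polynomials $z_j$ with
$\|z_j-\theta(g_j)\|_2<\e^2/2$ in $\cM$. They are supported in some ball $B_r$.
By \eqref{int}, we have $\|z_j\xi_n-\xi_ny_n(g_j)\|_2<\e^2/2$ for $\omega$-almost
all $n$. Lemma~\ref{local}, with $R=R(r)$ and $Z=W_n\setminus B_RP_n$, now gives
\eqref{tight}.

The element $\xi_n^R=e_{B_RP_n}\xi_n$ has operator norm at most $|B_R|$. Let
$R'\geq R$ satisfy \eqref{tight} with $\e/|B_R|$ in place of $\e$. Then, along
$\omega$, the element $\xi_ny_n(g)\xi_n^*$ is within $2\e$ of
$\xi_n^Ry_n(g)(\xi_n^{R'})^*$, which is supported in $B_{R'}P_nB_{R'}$. By
\eqref{int}, each matrix Fourier coefficient of $\theta(g)b$ at a point of
$G\times G^d$ is the limit of the corresponding coefficients of
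$\xi_ny_n(g)\xi_n^*$. By Lemma~\ref{fill}(a), an element of $G$ outside
$B_{R'}EB_{R'}$ is eventually mapped outside $B_{R'}P_nB_{R'}$. Hence
\begin{equation}\label{conf}
\|\theta(g)b-e_{B_{R'}EB_{R'}}(\theta(g)b)\|_2\le2\e\qquad\text{for all }g\in E.
\end{equation}
Let $r'\le q_E$ be a projection in $\theta(E)'$, and suppose that
$\theta(h_i)r'$ escapes from $E$ for some $h_i\in E$. Then so does
$\theta(h_i)r'b$. Since \eqref{conf} holds for every $\e$ with a suitable $R'$,
$$\|r'b\|_2^2=\langle\theta(h_i)b,\theta(h_i)r'b\rangle\to0 .$$
So $r'=0$.

Now let $E$ vary, and put $q_0=\bigwedge_{E\in\cE}q_E\in\theta(G)'$. Since
$|\cE|\le6+8|S|$, we have $\tau(q_0)\geq c-O(\delta)\geq c/2$. By the last
paragraph and Lemma~\ref{frame}(b), $\theta(\cdot)q_0$ has a full $(E,E)$-frame
for every $E\in\cE$. By Lemma~\ref{glue}, $\theta$ has a diagonal part $v$ with
$vv^*=q_0$.

It remains to pass this diagonal part to the groups near $G$. Let $\rho_g$ be
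right multiplication by $g^{-1}\otimes1$. The projection $ve_{\{1\}}v^*$ has trace
at least $c/2$ and commutes with every $\theta(g)\rho_g$. Choose a contractive
polynomial $z$ with $\|z-v\|_2\le\delta$, and put $Y=ze_{\{1\}}z^*$. Then
$$\|Y\|_{2,\Tr}\geq\sqrt{c/2}-2\delta,\qquad\|x_1Y-Y\|_{2,\Tr}=O(\delta),\qquad
\|[x_s\rho_s,Y]\|_{2,\Tr}=O(\delta)\quad(s\in S).$$
These norms depend only on a finite ball of $G$. So they take the same values for
some $\G\in\cW$ close to $G$. Let $\Theta$ now be a representation as in the
definition of $\cW$ for this $\G$, and let $p=\Theta(1)$. For $x\in\cM(\G)$, both
$\|xY\|_{2,\Tr}$ and $\|Yx\|_{2,\Tr}$ are at most $\|x\|_2$. Hence $pYp$ is
$O(\delta)$-close to $Y$, and is $O(\delta)$-invariant under conjugation by the
$\Theta(s)\rho_s$. By property $\mathrm{(T)}$, there is a nonzero projection of
finite trace in $p(\B(\ell^2\G)\vt A)p$ which commutes with all $\Theta(g)\rho_g$.

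Its range is a right $A$-module isomorphic to $q'(L^2A)^{k'}$, for some $k'$ and
some projection $q'\in\M_{k'}(A)$. This gives a row $\eta=\eta q'$ over
$L^2\cM(\G)$ with $\E_A(\eta^*\eta)=q'$ and
$\Theta(g)\eta=\eta(g\otimes\pi(g))$, where
$\pi\colon\G\to\U(q'\M_{k'}(A)q')$. Since $\G$ is ICC, the commutant of
$\{g\otimes\pi(g)\}$ lies in $\M_{k'}(A)$. Thus $\eta^*\eta=q'$, so $\eta$ is a
partial isometry. As $A$ is a factor, we may take $k'=1$. Then $\eta$ is a
diagonal part of $\Theta$, which is absurd.
\end{proof}

\begin{lem}\label{conseq}
If a finitely generated simple ICC group $\G$ with property $\mathrm{(T)}$
satisfies \eqref{D}, then it satisfies {\rm(i)--(iii)} of Theorem~\ref{generic}.
\end{lem}
\begin{proof}
We begin with (ii). A unital $*$-homomorphism $\Theta\colon M\to p\M_m(M)p$
preserves the normalized trace, and so does $\Theta(\cdot)r$ for each nonzero
projection $r\in\Theta(M)'$. So $\Theta(\cdot)r$ is orthogonal, with $d=0$, and
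has a diagonal part. The representation $\pi$ is finite dimensional, hence
trivial, because finitely generated linear groups are residually finite. Thus
there is an isometry $v\in\M_{m,1}(M)$ with $vv^*\le r$ and $\Theta(x)v=vx$ for
all $x\in M$. A maximal family of such isometries with orthogonal ranges
exhausts $p$. This proves (ii).

For (i), let $\Delta$ be the comultiplication of $L\Lambda$, given by
$\Delta(\lambda)=\lambda\otimes\lambda$. Choose $n\geq t,1/t$, and isomorphisms
$\iota$ and $\jmath$ of $M$ and $L\Lambda$ onto corners of $\M_n(L\Lambda)$ and
$\M_n(M)$, respectively. Then
$$\Theta=(\id\otimes\jmath\otimes\jmath)(\id\otimes\Delta)\iota
\colon M\to p\M_{n^3}(M\vt M)p=(M\vt M)^t$$
has trivial relative commutant, since $\Lambda$ is ICC. The identity
$(\tau\otimes\id)\Delta(x)=\tau(x)1$ shows that $\Theta$ is orthogonal, with
$d=1$. So we may assume that $\Theta(g)=g\otimes\pi(g)$, where
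$\pi\colon\G\to\U(M^t)$ has trivial relative commutant. By symmetry, $\Theta$ is
also orthogonal after the two tensor factors are exchanged. So \eqref{mix} gives
$\tau(\pi(g))\to0$ as $g\to\infty$. Since $\tau\circ\pi$ is a class function on
an ICC group, it vanishes off $1$. Hence $\pi$ extends to $M$, and (ii) shows that
$t=1$ and that $\pi$ is conjugate to the identity.

We can now identify $L\Lambda$ with $M$ by $\alpha$, and there is a unitary $v$
with $\Delta(g)v=v(g\otimes g)$ for all $g\in\G$. Put
$h(g)=\max_{\lambda\in\Lambda}|\tau(g\lambda^{-1})|$. Expanding
$\Delta(g)=\sum_\lambda\tau(g\lambda^{-1})\lambda\otimes\lambda$, we find
$$|\langle\Delta(g)(a\otimes b),(a'\otimes b')(g\otimes g)\rangle|
\le h(g)\,\|a'ga^*\|_2\|b'gb^*\|_2\qquad(a,b,a',b'\in M).$$
Approximating $v$ by a finite sum of elementary tensors, we get $\inf_gh(g)>0$.
By \cite[Theorem 3.1]{ipv}, this implies that $\mathbb T\Lambda$ and
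$\mathbb T\G$ are unitarily conjugate. Since $\G$ has no nontrivial character,
(i) follows.

For (iii), suppose that $M=B\rtimes\Lambda$ with $B$ diffuse and amenable. The
embedding $\Theta(b\lambda)=b\lambda\otimes\lambda$ of $M$ into $M\vt M$ is
orthogonal. Let $g\otimes\pi(g)$ come from a diagonal part. Consider
$L^2(M\vt M)$ as an $M$-bimodule, with $\Theta(M)$ on the left and $M\otimes1$ on
the right. It is generated by the $B$-central vectors $1\otimes u$,
$u\in\U(M)$, each of which generates a copy of $L^2M\otimes_BL^2M$. So it is
weakly contained in the coarse bimodule $L^2M\otimes L^2M$, and it has no nonzero
subbimodule contained in a multiple of the latter. It contains the bimodule
$L^2M\otimes\pi(1)L^2M$, on which $g$ acts on the left by $g\otimes\pi(g)$. The
conjugation representation of $\G$ on this bimodule contains $\pi$. Hence $\pi$
extends to $C^*_{\mathrm{red}}\G$, and by the uniqueness of the trace \cite{bkko},
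it extends to $M$. By Fell's absorption principle, our subbimodule is then
contained in a multiple of the coarse bimodule. This is a contradiction.
\end{proof}

To finish, we use Olshanskii's theorem \cite{olshanskii} in the following form,
which is contained in \cite[Theorem 1]{minasyan}. Let $G$ be an ICC hyperbolic
group, $Q\subset G$ a finite set, and $H_1,\ldots,H_l$ non-elementary subgroups
normalizing no nontrivial finite subgroup. Then there is an ICC hyperbolic
quotient of $G$ onto which each $H_i$ maps, with these further properties. The
quotient map is injective on $Q$. Elements of $Q$ have conjugate images only if
they are conjugate. The centralizer of each element of $Q$ maps onto the
centralizer of its image. Every element of finite order is the image of an
element of finite order.

Let $K$ be a nontrivial torsion-free hyperbolic group with property
$\mathrm{(T)}$, such as a torsion-free cocompact lattice in $Sp(2,1)$. Applying
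the theorem to the subgroups $G$ and $K$ of $G*K$, we see that $G$ is a limit of
ICC hyperbolic quotients with property $\mathrm{(T)}$. They are torsion-free if
$G$ is.

\begin{proof}[Proof of Theorem~\ref{generic}]
By the last remark, the quotients of the countably many ICC hyperbolic marked
groups $\G_0$ with property $\mathrm{(T)}$ form a dense open subset of $\cX_k$.
By Proposition~\ref{key} and Lemma~\ref{fill}, for each $\G_0$ and each datum,
the closed set $\overline{\cW}\cap\cX_k$ is nowhere dense in $\cX_k$. For a word
$w$, the condition that $w$ is trivial or normally generates the group is open.
It is dense, by Olshanskii's theorem applied to the normal closure of $w$. By the
Baire category theorem, a dense $G_\delta$ subset of $\cX_k$ consists of simple
ICC groups with property $\mathrm{(T)}$ which satisfy \eqref{D}. Now apply
Lemma~\ref{conseq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{monster}]
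We may replace the given group by a torsion-free ICC hyperbolic quotient $\G_0$
with property $\mathrm{(T)}$. It is tame, with the empty family.

We first note that every nontrivial finite subgroup $F$ of a tame group is
conjugate into a member of the family. Indeed, the nontrivial intersections of
$F$ with conjugates of the members are malnormal in $F$ and partition
$F\setminus\{1\}$. If they were all proper, each conjugacy class of such
subgroups $H$ would cover $|F|-[F:H]$ elements. This number is at least $|F|/2$
and less than $|F|-1$, so one class is too few and two are too many.

Let $G$ be a tame quotient of $\G_0$, and $U$ a neighborhood of $G$. By
Proposition~\ref{key} and Lemma~\ref{fill}(c), $G$ has an admissible quotient in
$U$ outside any given $\overline{\cW}$ (possibly $G$ itself). Next, let $H\le G$
be an infinite subgroup. We claim that $G$ has an admissible quotient in $U$ in
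which the image of $H$ is finite or everything. The group $G$ has no involutions,
and its nontrivial finite subgroups have finite normalizers. So if $H$ is
elementary, the maximal elementary subgroup $E$ containing it is infinite cyclic
and malnormal, and we apply Lemma~\ref{fill}(c) to $E$. If $H$ is non-elementary,
we apply Olshanskii's theorem to $H$ and a large ball $Q$. The statements on
conjugacy, centralizers and torsion show that the quotient is admissible.
Finally, by Lemma~\ref{fill}(c), $G$ has a proper admissible quotient in $U$. So
there are always two distinct choices with which to continue.

We enumerate the data and the finitely generated subgroups of $\G_0$, and apply
these steps in turn. After each step, we shrink $U$ to a small clopen set of
quotients of the current group, disjoint from the set $\overline{\cW}$ if one has
just been treated. Branching at every stage, we obtain a Cantor set of marked
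quotients $\G$ of $\G_0$. Each is the inductive limit of a sequence of admissible
quotients. It is ICC, has property $\mathrm{(T)}$, satisfies \eqref{D}, and its
finitely generated proper subgroups are finite.

Let $H<\G$ be a proper subgroup and $1\neq h\in H$. At some stage, $h$ lifts to a
conjugate $F$ of a member of the family. Any finite subgroup of $\G$ containing
$h$ lifts to a finite subgroup at a later stage. By admissibility and
malnormality, this lift lies in the image of $F$. Since $H$ is locally finite,
it is contained in the image of $F$. Thus $\G$ is quasifinite. Being ICC, it is
simple, and Lemma~\ref{conseq} applies. A finitely generated group has only
countably many markings, so we obtain continuum many isomorphism classes.
\end{proof}

\end{document}
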